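# A Kan–Thurston theorem for manifolds, and aspherical homology spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every closed smooth or PL $n$-manifold receives a degree one map from a closed aspherical $n$-manifold that is a homology isomorphism, with arbitrary local coefficients, in all degrees other than $n/2$. In odd dimensions the map is therefore acyclic. A relative version makes the boundary of any null-bordism $\pi_1$-injective with the same control on homology. We deduce that aspherical integral homology $n$-spheres exist for all $n\not\equiv2\pmod 4$. These are exactly the dimensions allowed by the Hopf conjecture.

## 1. Introduction

Lin and Wang [LW] ask which properties can be kept when a manifold is made to bound $\pi_1$-injectively. Hausmann proved in 1981 that every bounding manifold bounds $\pi_1$-injectively (see [LW]). One can keep asphericity [DJW], residual finiteness [LR, LW] and finiteness [LW] of the fundamental group. These constructions do not preserve the homology of the null-bordism. For empty boundary, keeping both asphericity and homology amounts to a basic question: *what can the homology of a closed aspherical manifold be?*

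Two classical theorems each give half of an answer.

* The Kan–Thurston theorem [KT] gives an aspherical complex with the homology of any given connected complex. For finite complexes it can be chosen finite [BDH] and locally CAT(0) [Le]. It does not turn manifolds into manifolds.
* Hyperbolization [Gr, DJ] turns manifolds into aspherical manifolds, but the resulting map is only surjective on homology.

Leary [Le, §12] observes that $S^2$ rules out a "Kan–Thurston hyperbolization" in general. In dimension three one can preserve homology [My, Ru].

In higher dimensions even spheres have been difficult. Flat rational homology spheres exist in all odd dimensions [Sz], and Luo [Lu] found an aspherical rational homology 4-sphere. Ratcliffe and Tschantz [RT] constructed aspherical integral homology 4-spheres, solving Problem 4.17 of Kirby's list. I know of no earlier aspherical integral homology sphere of dimension at least five.

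We show that the two classical theorems can be combined everywhere outside the middle degree.

**Theorem A.** *Let $M$ be a compact connected PL $n$-manifold, $n\ge2$. There are a compact connected PL $n$-manifold $M'$ with $\partial M'=\partial M$ and a map $f:M'\to M$, equal to the identity on the boundary, with the following properties.*

1. *Each component of $\partial M$ is $\pi_1$-injective in $M'$. If all these components are aspherical, in particular if $M$ is closed, then $M'$ is aspherical.*
2. *For every local system $\mathcal A$ on $M$ and every $i\neq n/2$, the map $f_*:H_i(M';f^*\mathcal A)\to H_i(M;\mathcal A)$ is an isomorphism.*
3. *The map $f$ has degree one and pulls back the stable tangent bundle of $M$ to that of $M'$. If $M$ is smooth, then $M'$ can be taken smooth, and this holds for the tangent vector bundles.*

Thus every closed smooth or PL manifold of odd dimension is homotopy equivalent to a plus construction on a closed aspherical manifold of the same dimension. In odd dimensions, asphericity puts no restriction on the cohomology ring, the cohomology operations or the stable characteristic classes.

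In the setting of [LW], apply the theorem to a simply connected spin null-bordism. It shows that every closed oriented 3-manifold $Y$ bounds $\pi_1$-injectively a spin 4-manifold with $H_1=0$, which is aspherical if $Y$ is.

**Theorem B.** *For every $n\ge1$ with $n\not\equiv2\pmod4$ there is a closed smooth aspherical $n$-manifold with the integral homology of $S^n$. For every $n\ge4$ with $n\equiv0,1\pmod4$ there is a compact smooth acyclic aspherical $n$-manifold whose boundary is aspherical and $\pi_1$-injective.*

The Hopf conjecture asserts that $(-1)^k\chi\ge0$ for closed aspherical $2k$-manifolds. If it holds, both lists of dimensions in Theorem B are complete in the stated ranges, and the exception $i=n/2$ in Theorem A is necessary in every even dimension. We make no claim about curvature or residual finiteness.

**Method.** We find codimension two submanifolds of $M$, crossing normally, whose exterior can be cut into products of intervals and polygons (§§2–5). Satellite operations then turn each of these submanifolds into either a product with a circle or a product of surfaces (§6). Finally we replace their normal discs by fibre surfaces of torus knots (§7). This makes the manifold aspherical, and the monodromies kill the new homology outside the middle degree.

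Several ingredients adapt known ideas:

* the hierarchies are in the spirit of [Da, FR];
* Lemma 3.1 follows [AI];
* Lemma 3.2 is a geometric form of the shelling recursion for the $cd$-index [St, Lee];
* the doubling move of §6 is modelled on [DE];
* §7 uses a form of knot surgery [FS];
* products of bounded surfaces, used in §8, also serve as building blocks in [Ed].

We work in the PL category, except where stated. Manifolds need not be connected or orientable.

## 2. Hierarchies

A *manifold with faces* is a compact manifold $P$ whose boundary is a union of finitely many codimension zero submanifolds, its *faces*. Near a point lying in exactly $k$ faces, we require them to look like the coordinate faces of $[0,\infty)^k\times\mathbb R^{\dim P-k}$. Components of faces are called *facets*. Faces and products are again manifolds with faces.

Let $Y\subset P$ be a two-sided proper hypersurface transverse to the faces. We write $P|Y$ for $P$ cut open along $Y$. The two copies of $Y$ form one new face.

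A *box* is a product of intervals and polygons with at least four sides. A point counts as a box. Call $P$ **good** if finitely many successive cuts turn it into a disjoint union of boxes, up to facet-preserving homeomorphism.

**Lemma 2.1.** *If $P|Y$ is good, so is $P$. Products and faces of good manifolds are good. The circle is good. So is every connected planar surface with at least two boundary circles, with any arrangement of corners.*

*Proof.* The first assertion is the definition. In a product, cut one factor at a time. Cuts of $P$ induce cuts of its faces, and facets of boxes are boxes. Cut a circle at a point. Cut a planar surface along arcs joining different boundary circles until it is a disc; the last cut creates four corners. ∎

Call $P$ **taut** if, in the universal cover of each component, every finite family of pairwise intersecting facets has nonempty contractible intersection. We include the empty family, so the cover itself must be contractible. If the boundary is the only face, tautness says that all components of $P$ and $\partial P$ are aspherical and that the boundary components are $\pi_1$-injective.

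**Lemma 2.2.** *Products and faces of taut manifolds are taut. If $P|Y$ is taut, then $P$ is taut and each component of $P|Y$ is $\pi_1$-injective in $P$. In particular, good manifolds are taut.*

*Proof.* A facet of a product is a facet of one factor times the other factor, which gives the assertion about products. A facet $F$ of a universal cover is contractible, so it is the universal cover of its image. Its own facets are its nonempty intersections with the other facets. This gives the assertion about faces.

Suppose $P|Y$ is taut. The components of $Y$ are then aspherical and $\pi_1$-injective on both sides. So the universal cover of a component of $P$ is a tree $T$ of spaces. Its vertex and edge spaces are universal covers of components of $P|Y$ and $Y$. This proves injectivity.

A facet $A$ of this cover is a connected graph of facets of vertex spaces. A facet of a vertex space meets each adjacent edge space in a connected or empty set. Hence the graph maps locally injectively to $T$, and is identified with a subtree $T_A$. In particular, $A$ meets each vertex space in at most one facet.

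Suppose facets $A$ and $B$ meet in some vertex space, and let $e$ be an adjacent edge of $T_A\cap T_B$. In that vertex space, $A$, $B$ and the edge space of $e$ meet pairwise, so they have a common point. Therefore $A$ and $B$ also meet in the next vertex space. By induction they meet in every vertex space of $T_A\cap T_B$.

Now let $A_1,\dots,A_k$ meet pairwise. By Helly's property for trees, $T_0=\bigcap T_{A_i}$ is a nonempty subtree. By tautness of $P|Y$, the set $\bigcap A_i$ meets each vertex and edge space of $T_0$ in a contractible set. It is a tree of contractible spaces, so it is contractible.

Finally, intervals and polygons with at least four sides are taut, and hence so are boxes. ∎

## 3. Triangulations with good dual cells

Call a sphere *polytopal* if it is isomorphic to the boundary complex of a convex polytope. The empty sphere is included.

**Lemma 3.1** (cf. [AI]). *Let $X$ be a compact polyhedron that is an $n$-manifold without boundary, except possibly at one point $v$. Then $X$ has a triangulation, with $v$ as a vertex, in which every nonempty simplex other than $v$ has polytopal link.*

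*Proof.* Start with a triangulation $K_0$ having $v$ as a vertex. For each vertex $u\ne v$, choose a PL chart identifying its closed star with an $n$-simplex. Let $K_1$ be a subdivision on which all these charts are simplexwise linear. In the chart of $u$, let $g_u$ be the sum of the distances to the hyperplanes spanned by the $(n-1)$-simplices of $K_1$. This is a convex PL function that bends strictly along each of these hyperplanes.

Every subdivision of a finite complex is refined by some iterated derived subdivision (Zeeman's lemma; see [AI]). So there is an iterated stellar subdivision $K$ of $K_1$ on which all the $g_u$ are simplexwise linear. There is also a function $g$, linear on the simplices of $K$, that is strictly convex across every $(n-1)$-simplex of $K$ not contained in the $(n-1)$-skeleton of $K_1$. To construct it, start with zero and lower the value at each successive new vertex by a sufficiently small amount.

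For small $\varepsilon>0$, the function $g_u+\varepsilon g$ is strictly convex across every interior $(n-1)$-simplex of $K$ in the chart of $u$. Its graph is the lower boundary of a convex polytope, so links of interior vertices are polytopal. Every vertex of $K$ other than $v$ is interior to some chart. Links in polytopal simplicial spheres are polytopal, which handles the remaining simplices. ∎

For a simplicial PL sphere $L$ with vertex set $V$, define its *dual cell*
$$P(L)=\{x\in[0,1]^V:\operatorname{supp}x\in L\},$$
where the empty support is allowed. Its facets are the sets $\{x_u=1\}$. The cell and all nonempty intersections of its facets are balls. We have $P(L*L')=P(L)\times P(L')$. The dual cell of $S^0$ is an interval, and that of a $k$-cycle is a $k$-gon.

For a simplicial ball $B$, let $B^+$ be $B$ with its boundary coned off. Suppose that $L$ is a union of two balls $A,B$ meeting in their common boundary. Then
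$$P(A^+)\text{ and }P(B^+)\text{ good}\quad\Longrightarrow\quad P(L)\text{ good}.\tag{1}$$
Indeed, glue $P(A^+)$ to $P(B^+)$ along the facets of the two cone points. The intersections of facets in the result are indexed by the simplices of $L$. Each is either one of the original balls or two balls glued along a common facet, and so is a ball. Coning inductively identifies the result with $P(L)$.

Write $\operatorname{sd}$ for barycentric subdivision.

**Lemma 3.2.** *If $L$ is polytopal, then $P(\operatorname{sd}L)$ is good.*

*Proof.* We use PL regular cell complexes. In this proof, call such a sphere $L$ good if $P(\operatorname{sd}L)$ is good, and form $B^+$ by attaching a single cell to $\partial B$. Barycentric subdivision turns that cell into a cone, so (1) still applies.

Let $X,U,V$ be balls with common boundary $\Gamma$. Form a sphere $\Theta(X,U,V)$ by attaching three cells to their union, along $X\cup U$, $X\cup V$ and $U\cup V$. We claim that
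$$X^+,\ U^+,\ V^+,\ \Gamma\text{ good}\quad\Longrightarrow\quad\Theta(X,U,V)\text{ good}.\tag{2}$$
Let $a,b$ be the centres of the two cells adjacent to $X$. Apply (1) to the ball $\operatorname{sd}X*\{a,b\}$ and its complementary ball. The two resulting spheres are $\operatorname{sd}(X^+)*S^0$ and $\operatorname{sd}\Theta(e,U,V)$, where $e$ is a single cell with boundary $\Gamma$. Repeat with $U$ and $V$. What remains is the join of $\operatorname{sd}\Gamma$ with a hexagon. This proves (2).

Now let $R$ be a convex $d$-polytope, $d\ge1$. Let $L_R$ be the boundary of its polar, with one cell $G^*$ for each nonempty proper face $G$ of $R$. Order the vertices $v_1,\dots,v_m$ of $R$ by a generic linear function $h$. By [BM], the complex $B_t=v_1^*\cup\dots\cup v_t^*$ is a ball for $1\le t<m$.

We show by induction on $d$, and then on $t$, that every $B_t^+$ is good. This suffices, since $B_{m-1}^+=L_R$. The case $d=1$ is clear. For $t=1$ we have $\operatorname{sd}B_1^+=\operatorname{sd}(\partial v_1^*)*S^0$, and the induction on $d$ applies.

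Let $1<t<m$. Call a vertex *earlier* or *later* according to its position relative to $v_t$. Define subcomplexes of $L_R$ as follows:

* $G^*\in X$ if $G$ contains an earlier and a later vertex;
* $G^*\in U$ if $G$ contains $v_t$ and an earlier vertex;
* $G^*\in V$ if $G$ contains $v_t$ and a later vertex.

Any two of these have the same intersection $\Gamma$, and
$$\partial B_{t-1}=X\cup U,\qquad \partial v_t^*=U\cup V,\qquad \partial B_t=X\cup V.$$

Consider the $(d-1)$-polytope $R'=R\cap\{h=h(v_t)\}$. Its nonempty proper faces are $v_t$ and the slices of the faces $G$ with $G^*\in X$. Hence $L_{R'}=X^+$, and $\Gamma$ is the boundary of the added cell. So $X^+$ and $\Gamma$ are good by induction.

The vertex figure of $R$ at $v_t$ is also a $(d-1)$-polytope. Its vertices correspond to the descending and ascending edges at $v_t$, and both kinds occur. The complexes $U$ and $V$ are balls of the form $B_s$ for this polytope, with respect to small perturbations of $h$ and $-h$. So $U^+$ and $V^+$ are good by induction.

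Splitting $B_t^+$ along $\partial B_{t-1}$ gives the spheres $B_{t-1}^+$ and $\Theta(X,U,V)$. Now apply (1) and (2). ∎

## 4. Marked manifolds

Fix a convex PL disc $D$ with centre $0$, and regard its boundary as one face. A *tube* in $P$ is a compact codimension zero submanifold with a product structure $N=Z\times D$, whose frontier is $Z\times\partial D$. Its *core* $Z=Z\times0$ may be disconnected. A subset of $P$ is *vertical* in $N$ if it meets $N$ in a union of discs $z\times D$.

A *marking* of $P$ is a finite family of tubes $N_j=Z_j\times D$ with the following properties.

* In each tube, the faces of $P$ and the other tubes are vertical.
* The product structures commute. That is, for each nonempty set $J$ of indices,
$$\bigcap_{j\in J}N_j=Z_J\times D^J,\qquad Z_J=\bigcap_{j\in J}Z_j,$$
and the $j$-th disc factor gives the product structure coming from $N_j$.
* These structures extend, with the same properties, over a slightly larger disc.

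Each $Z_J$ is marked by the remaining tubes. Faces and products of marked manifolds are marked in the obvious way.

Cuts of marked manifolds are always vertical. Collars and bicollars are taken compatible with one another and, inside a tube, to be products with $D$. Where they are not given explicitly, they are constructed by the usual induction, starting from the deepest intersections.

Cutting $P$ along the frontiers of all its tubes gives
$$\bigsqcup_J P_J\times D^J.$$
Here $P_J$ is the exterior in $Z_J$ of the remaining tubes, and $Z_\emptyset=P$. We call the unmarked manifolds with faces $P_J$ the *pieces* of $P$.

A marked manifold is **good**, or **taut**, if all its pieces are. By §2, both properties pass to faces, to products, and from $P|Y$ to $P$. They also pass from $P$ to each $Z_J$.

A *mark* on a surface is a disc component of a tube. Let $D_m$ be a disc with $m\ge1$ marks in its interior. It is good by Lemma 2.1.

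**Lemma 4.1.** *Let $P$ be a good marked manifold.*

(a) *(Removing a corner.) Let $A,B$ be two faces. Their collars overlap in $(A\cap B)\times[0,1]^2$. Merge $A$ and $B$ into one face, and add a tube $(A\cap B)\times d$, where $d$ is a disc in the interior of the square. The result is good.*

(b) *(Creating a corner.) Suppose $\partial P$ is the only face, and a vertical hypersurface $G\subset\partial P$ divides it into good marked manifolds $A$ and $B$. Then $P$ is good with the two faces $A,B$.*

*Both statements also hold with "taut" in place of "good".*

*Proof.* For (a), cut along the inner boundaries of the two collars. This gives $P$, $A\times I$, $B\times I$, and the product of $A\cap B$ with a triangle having one mark. The marked triangle is good by Lemma 2.1.

For (b), cut off a collar $\partial P\times I$. Then cut the collar along $G\times\{\pm1\}\times I$, where $G\times[-1,1]$ is a bicollar of $G$. This gives $P$, $A\times I$, $B\times I$, and the product of $G$ with a pentagon. ∎

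**Lemma 4.2.** *Let $a,b\ge1$, and suppose the marks of $D_a\times0$ and $D_b\times1$ are partitioned into pairs. They extend to a good marking of $D\times[0,1]$ by disjoint tubes. The cores are arcs joining the paired marks, together with two circles.*

*Proof.* Put $m=(a+b)/2$. Apply Lemma 4.1(a) to $D_m\times I$, with $A$ the side annulus and $B$ the two ends. We obtain a good marked 3-ball with one face, whose cores are $m$ arcs and two circles.

Choose a homeomorphism from its boundary to $\partial(D\times[0,1])$ that takes marks to marks and realizes the given pairing. Extend it over the ball. Now apply Lemma 4.1(b), with $A$ the side annulus of $D\times[0,1]$ and $B=D_a\sqcup D_b$. ∎

We call these marked balls *good tangles*. The product structure of an arc tube can be made to match given parametrizations of its end discs, provided their orientations are compatible. This means opposite orientations for two marks on the same end of $D\times[0,1]$, and equal orientations for marks on different ends.

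## 5. Every manifold has a good marking

Let $M$ be as in Theorem A. If $\partial M\neq\emptyset$, attach a cone on $\partial M$ with vertex $v$. Triangulate the resulting space by a complex $K$ as in Lemma 3.1, and put $T=\operatorname{sd}K$.

Colour each vertex of $T$ by the dimension of the corresponding simplex $\sigma$ of $K$. The link of that vertex is $\operatorname{sd}\partial\sigma*\operatorname{sd}\operatorname{lk}\sigma$. By Lemma 3.2, its dual cell is good unless $\sigma=v$.

Use the standard cubical model
$$|T|=\{x\in[0,1]^{\operatorname{Vert}T}:\operatorname{supp}x\in T,\ \max x=1\}.$$
Let $x_i$ be the sum of the coordinates of colour $i$; at most one of these is nonzero. Then $X_i=\{x_i=1\}$ is the disjoint union of the dual cells of the vertices of colour $i$.

**Convention for the boundary.** If $\partial M\ne\emptyset$, delete from $|T|$ the open neighbourhood of $v$ on which all other coordinates are less than $1/4$. What remains is a copy of $M$. The dual cell of $v$ becomes a collar $C\cong\partial M\times I$.

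We do not count $\partial M$ as a face, and no tube or cut will meet it. For the $n$-dimensional piece containing $C$, we extend the meaning of "good" by allowing $C$ to remain alongside the boxes at the end. We never take faces or products of this piece.

When discussing tautness, we first attach cells of dimension at least three to $\partial M$ to make its components aspherical. No cells are attached if they are already aspherical. With this convention $C$ is taut. Indeed, its universal covers are contractible, and their facets are the cells dual to the vertices of a lifted barycentric triangulation of $\partial M$. That triangulation is flag, so pairwise intersecting facets meet in a ball. The gluing argument of Lemma 2.2 is unaffected by the attached cells.

**Proposition 5.1.** *The manifold $M$ has a good marking by tubes $N_1,\dots,N_{n-1}$ in its interior, such that every component of every tube is null-homotopic in $M$.*

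*Proof.* Put $y_j=\max(x_0,\dots,x_j)$. Choose numbers $b_j,c_j$ and nondegenerate closed intervals $I_j$ in the order
$$\tfrac12<b_1<c_1<I_1<b_2<c_2<I_2<\dots<I_{n-1}<1.$$
Fix $j$, and choose a PL family of increasing homeomorphisms $\lambda_s:[0,c_j]\to[0,s]$, for $s\in[c_j,1]$, each fixing $[0,b_j]$.

We work in $X_{j+1}\cup\dots\cup X_n$. Applying $\lambda_s$ to $x_0,\dots,x_{j-1}$ identifies $\{y_{j-1}\ge c_j\}$ with $\{y_{j-1}=c_j\}\times[c_j,1]$. Varying $x_j$ alone gives a product structure on $\{x_j\ge c_j\}$. These two collars commute, preserve each $X_i$ with $i>j$, and fix every coordinate whose value is at most $b_j$. They make
$$N_j=\{y_{j-1}\in I_j,\ x_j\in I_j\}$$
a tube with disc $I_j\times I_j$.

For $l<j$, the tube $N_l$ and its product structure involve only $x_0,\dots,x_l$, at values below $b_j$. So the tubes form a marking, and the two collars are compatible with the earlier tubes. Also $N_j\subset\{x_j\ge1/2\}$, and this set deformation retracts to $X_j$, a disjoint union of balls. Thus the components of $N_j$ are null-homotopic.

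Put $W_j=X_0\cup\dots\cup X_j$ and $N_n=\emptyset$. We prove by induction on $j$ that the following manifolds are good when marked by $N_1,\dots,N_j$:

* $W_j$, with faces $W_j\cap X_i$ for $i>j$;
* each $X_i$ with $i>j$, with faces $X_i\cap W_j$ and $X_i\cap X_l$ for $l>j$, $l\ne i$.

For $j=0$ these are disjoint unions of good dual cells, and possibly $C$.

Let $j\ge1$. The manifold $W_j$ misses $N_j$ and is obtained by gluing $W_{j-1}$ and $X_j$ along a common face. So it is good. For $i>j$, passing from stage $j-1$ to stage $j$ merges the faces $\{y_{j-1}=1\}$ and $\{x_j=1\}$ of $X_i$ and adds the tube $N_j\cap X_i$. This is exactly the operation of Lemma 4.1(a).

Since $W_n=M$, the proof is complete. ∎

## 6. Simplifying the cores

Call a closed connected marked manifold *standard* if it has one of two forms:

* $Y\times S^1$, with $Y$ marked and the circle unmarked;
* a product of closed orientable marked surfaces of positive genus, where a point counts as the empty product.

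Put $r=n-1$.

**Proposition 6.1.** *The marking of Proposition 5.1 can be chosen so that every component of $Z_j$, marked by $N_1,\dots,N_{j-1}$ only, is standard, for $1\le j\le r$.*

*Proof.* Let $Z$ be a union of components of $Z_j$, marked by all the other tubes. It is good. Suppose $N'$ is a tube in the interior of $Z\times D$ which, together with the other tubes, gives a good marking of $Z\times D$. Replace the part $Z\times D$ of $N_j$ by $N'$.

The new marking of $M$ is good. To see this, cut along $Z\times\partial D$. The inside is good by assumption, and the pieces of the outside are components of the old pieces. Components of tubes remain null-homotopic, since tubes only shrink.

We use three moves of this kind.

**Move 1: parallel copies.** Since $Z\times D_2$ is good, we may replace $Z$ by two parallel copies.

**Move 2: doubling.** Let $Y\subset Z$ be a vertical two-sided hypersurface such that $Z|Y$ is good. Then $Y$ is good, since its copies form a face of $Z|Y$. Write $Z=(Z|Y)\cup(Y\times I)$.

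Over $Z|Y$, use the marking $(Z|Y)\times D_2$, with the two marks oppositely oriented. Over $Y\times I$, use the product of $Y$ with a good tangle that joins the two marks at each end to each other. Both parts are good, and hence so is their union.

This replaces $Z$ by the double of $Z|Y$ and two copies of $Y\times S^1$. The other tubes induce the doubled marking on the first and the product marking on the others.

**Move 3: removing a sphere factor.** Suppose $Z=S^2\times Z'$, where $S^2$ has four marks. Then $Z'$ is good, since it occurs in the core of a tube of $Z$. Choose disjoint discs $\Delta_1,\dots,\Delta_4\subset S^2$, each containing one mark in its interior. Choose disjoint discs $d_1,\dots,d_4$ in the interior of $D$, with alternating orientations. We build a new tube in $S^2\times D$ as follows.

* Over the complement of the $\Delta_i$, use all four discs $d_1,\dots,d_4$.
* Over $\Delta_1$ and $\Delta_2$, use only $d_3,d_4$.
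* Over $\Delta_3$ and $\Delta_4$, use only $d_1,d_2$.
* Along each $\partial\Delta_i$, insert the product of a circle with a good tangle that joins the two disappearing marks and continues the other two.

Together with the four vertical tubes over the marks of $S^2$, this is a good marking. Indeed, it can be cut into the product of a four-holed sphere with $D_4$, copies of $D_1\times D_2$, and products of a circle with a good tangle.

The new core consists of tori. Two of them are the doubles of the annuli complementary to $\Delta_1\cup\Delta_2$ and to $\Delta_3\cup\Delta_4$. The others come from the circles in the tangles. Multiplying by $Z'$, we replace $Z$ by finitely many products of a marked torus with $Z'$.

**The procedure.** We treat $j=1,\dots,r$ in order. At stage $j$, first apply Move 1 to every tube other than $N_j$.

Cut $Z_j$ along the frontiers that those tubes had *before* this move. We obtain manifolds $M_J\times(D_2)^{J\setminus\{j\}}$, where $j\in J$ and $M_J$ is an old piece. Next cut each $M_J$ into boxes. This gives a sequence of good marked manifolds
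$$Z_j=Q_0,\ Q_1,\ \dots,\ Q_m,\qquad Q_a=Q_{a-1}|Y_a.$$
Here $Q_a$ has $a$ faces, and each component of $Q_m$ is a product of a box with copies of $D_2$.

Let $\widehat Q_a$ be the closed marked manifold obtained by doubling $Q_a$ successively along its $a$ faces. Let $\widehat Y_a$ be the preimage of $Y_a$ in $\widehat Q_{a-1}$. The manifold $\widehat Q_{a-1}|\widehat Y_a$ can be cut into copies of $Q_a$, so it is good. Its double is $\widehat Q_a$. Thus $m$ applications of Move 2 replace $Z_j$ by $\widehat Q_m$ and copies of the manifolds $\widehat Y_a\times S^1$. The latter have standard components.

Consider a component of $Q_m$. Facets coming from different factors intersect, whereas facets in the same face are disjoint. So each face comes from at most one factor, and doubling can be done factor by factor:

* an interval gives circles;
* a polygon with $k\ge4$ sides gives closed orientable surfaces whose Euler characteristics are positive multiples of $1-k/4\le0$;
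* $D_2$ gives spheres with four marks.

Each component of $\widehat Q_m$ is a product of such factors. If it has a circle factor, it is standard. Otherwise, use Move 3 to remove its sphere factors one at a time.

Now all components of $Z_j$ are standard, and they remain so when we forget the tubes of index greater than $j$. Later stages change $N_1,\dots,N_j$ only by Move 1. This duplicates components and marks, which preserves standardness. ∎

## 7. Proof of Theorem A

Fix a marking as in Proposition 6.1.

### The construction

Define $\xi_j:Z_j\to S^1$ on each component as follows. On $Y\times S^1$, use the projection. On a product of surfaces, take the sum of one map from each factor, each surjective on $\pi_1$.

After a homotopy, $\xi_j$ is PL and constant on the disc fibres of all other tubes. To arrange this, precompose it with commuting maps, supported in the slightly enlarged tubes, that collapse those discs.

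Choose $2r$ distinct primes $p_1,q_1,\dots,p_r,q_r$, and put $m_j=p_jq_j$. The exterior $E_j$ of the $(p_j,q_j)$ torus knot fibres over $S^1$. Its fibre $F_j$ is a surface of positive genus with one boundary circle. The monodromy can be taken to fix a boundary collar, and it acts on $H^1(F_j;\mathbb Z)$ with characteristic polynomial
$$\frac{(t^{m_j}-1)(t-1)}{(t^{p_j}-1)(t^{q_j}-1)}=\Phi_{m_j}(t),$$
the $m_j$-th cyclotomic polynomial. Collapsing the complement of the collar to a point in each fibre gives a continuous map $E_j\to S^1\times D$ over $S^1$. It is a homeomorphism over $S^1\times(D\setminus0)$, and we use it to identify the boundaries.

For each $J$, let $B_J\to M_J$ be the pullback of
$$\prod_{j\in J}E_j\longrightarrow(S^1)^J$$
by $(\xi_j)_{j\in J}$. Its fibre is $\prod_{j\in J}F_j$. Since the $\xi_j$ are constant on the discs of the other tubes, the $B_J$ fit together along their faces exactly as the $M_J\times D^J$ do. Their union is a compact PL manifold $M'$ with boundary $\partial M$.

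The collapsing maps define $f:M'\to M$. Its point preimages are connected, so $M'$ is connected.

### Asphericity and injectivity

Each $M_J$ is good and hence taut. Each $F_j$ is taut. The universal cover of a component of $B_J$, with its faces, is the product of the universal covers of a component of $M_J$ and of the $F_j$, $j\in J$. So $B_J$ is taut.

Cutting $M'$ successively along the preimages of the tube frontiers gives the $B_J$. By Lemma 2.2, the space $M'$, with the auxiliary cells of §5 attached, is aspherical, and the components of $C$ are $\pi_1$-injective in it. The auxiliary cells do not affect fundamental groups, and there are none if the boundary components are aspherical. This proves (1).

### The tangent bundle

Regard $E_j$ as a smooth bundle for a moment. For large $N$, embed it in $S^1\times D\times\mathbb R^N$ over $S^1$, by the standard inclusion near the boundary. Its normal bundle is oriented and is trivialized near $\partial E_j$.

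Since $\pi_2SO(N)=0$, the only obstruction to extending this trivialization lies in $H^2(E_j,\partial E_j;\mathbb Z/2)=\mathbb Z/2$. It is detected on a fibre. There it is $w_2$ of the stable normal bundle of the closed orientable surface $F_j\cup D$, and so it vanishes.

We obtain a codimension zero embedding
$$E_j\times[-1,1]^N\longrightarrow S^1\times D\times\mathbb R^N$$
over $S^1$, standard near $\partial E_j$. By fibrewise triangulation we may take it to be PL.

Pull these embeddings back by the $\xi_j$, using a separate copy of $\mathbb R^N$ for each $j$. Over $B_J$, use them for $j\in J$, and use the inclusion of the cube for $j\notin J$. The resulting maps agree on common faces. They give a codimension zero embedding
$$M'\times[-1,1]^{rN}\longrightarrow M\times\mathbb R^{rN}.$$
The induced map $M'\to M$ is homotopic to $f$ relative to the boundary, by straight lines in the disc factors. So $f$ pulls back the stable tangent bundle of $M$ to that of $M'$.

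A vector bundle structure on the stable tangent bundle of a PL manifold is realized by a smoothing, and this also holds relative to the boundary [HM]. This gives the smooth statement. Finally, $f$ preserves orientation characters and is a homeomorphism over $M_\emptyset$, so it has degree one. This proves (3).

### Homology

Let $\mathcal A$ be a local system on $M$. We use the Leray spectral sequence
$$E_2^{p,q}=H^p(M;R^qf_*f^*\mathcal A)\ \Longrightarrow\ H^{p+q}(M';f^*\mathcal A).$$

The space $M'$ is the fibre product over $M$ of the $r$ spaces obtained by modifying one tube each. For the $j$-th of these, the first derived direct image of $\mathbb Z$ is supported on $Z_j$. There it is the local system $\mathcal H_j$ with stalk $H^1(F_j)$, pulled back from $S^1$ by $\xi_j$.

The preimage $f^{-1}(x)$ is homeomorphic to the product of the $F_j$ with $x\in Z_j$. By proper base change and the Künneth formula, cup products therefore give
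$$E_2^{p,q}=\bigoplus_{|J|=q}H^p\Big(Z_J;\ \mathcal A\otimes\bigotimes_{j\in J}\mathcal H_j\Big).\tag{3}$$
The row $q=0$ is $H^*(M;\mathcal A)$.

**Claim.** *If $q>0$, then $E_2^{p,q}=0$ unless $p+q=n/2$.*

Let $Z$ be a component of $Z_J$, where $|J|=q>0$. It is null-homotopic in $M$, so $\mathcal A$ is constant on it. The stalk $B$ of the coefficient system in (3) is a module over
$$\Lambda=\mathbb Z[t_i:i\in J]/(\Phi_{m_i}(t_i):i\in J).$$
Since the $m_i$ are pairwise coprime, $\Lambda$ is a ring of cyclotomic integers in which $t_i$ is a primitive $m_i$-th root of unity. A loop $\gamma$ in $Z$ acts on $B$ by the scalar
$$\mu(\gamma)=\prod_{i\in J}t_i^{\deg(\xi_i\circ\gamma)}.$$

Put $j=\max J$. If $\deg(\xi_j\circ\gamma)=1$, then the order of $\mu(\gamma)$ is divisible by the two primes $p_j$ and $q_j$. We have $\Phi_m(1)=1$ whenever $m$ has two distinct prime factors. Hence $1-\mu(\gamma)$ is a unit of $\Lambda$. So $\gamma$ has no nonzero invariants or coinvariants on any $\Lambda$-module.

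By Proposition 6.1, there are two cases.

* $Z=Y\times S^1$, and $\xi_j$ has degree one on the circle. Then $H^*(S^1;B)=0$, so $H^*(Z;B)=0$.
* $Z=\Sigma_1\times\dots\times\Sigma_s$ is a product of closed orientable surfaces, each containing a loop on which $\xi_j$ has degree one. Here $2s=n-2q$. If $s>0$, the groups $H^0(\Sigma_1;B)$ and $H^2(\Sigma_1;B)$ are the invariants and coinvariants, so they vanish. The group $H^1(\Sigma_1;B)$ is a $\Lambda$-module on which loops in the other factors act by the same scalars. By induction on $s$, the cohomology $H^*(Z;B)$ is concentrated in degree $s=n/2-q$.

This proves the claim.

It follows that the edge map $f^*:H^i(M;\mathcal A)\to H^i(M';f^*\mathcal A)$ is surjective for $i\ne n/2$. It is injective in all degrees by Poincaré–Lefschetz duality, since $f$ has degree one.

Finally, apply this to the local system $\operatorname{Hom}(\mathcal A,\mathbb Q/\mathbb Z)$. The natural isomorphism
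$$H^i(-;\operatorname{Hom}(\mathcal A,\mathbb Q/\mathbb Z))\cong\operatorname{Hom}(H_i(-;\mathcal A),\mathbb Q/\mathbb Z)$$
gives (2). Theorem A is proved. ∎

## 8. Proof of Theorem B

For odd $n\ge3$, apply Theorem A to $S^n$. For $n=1$, take the circle.

In dimensions divisible by four we must also avoid middle-dimensional homology. Unless other faces are specified, a manifold in this section has its boundary as its only face.

**Lemma 8.1.** *Let $A$ and $B$ be connected taut manifolds with nonempty boundary, with $\dim B$ even. There are a taut manifold $X$ with $\partial X=\partial(A\times B)$ and an integral homology equivalence $X\to A\times B$ that is the identity on the boundary.*

*Proof.* The product $A\times B$ is taut with its two natural faces. Merge them by Lemma 4.1(a). This introduces a tube $\partial A\times\partial B\times D$ with taut exterior.

The manifold $\partial B\times D$ has odd dimension and aspherical boundary components. Theorem A, applied to each component, gives a taut manifold $V$ and a homology equivalence $V\to\partial B\times D$ that is the identity on the boundary.

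Replace the tube by $\partial A\times V$. The result $X$ is taut by Lemma 2.2. The natural map to $A\times B$ is a homology equivalence by the Künneth and Mayer–Vietoris sequences. ∎

**Lemma 8.2.** *There is a taut acyclic 4-manifold.*

*Proof.* Let $P$ be a pair of pants with boundary circles $a_1,a_2,a_3$. Apply Lemma 8.1 with $A=B=P$ to obtain $X$. The nine disjoint tori $T_{ij}=a_i\times a_j$ cut $\partial X=\partial(P\times P)$ into six copies of $S^1\times P$.

The reduced homology of $X$ is $\mathbb Z^4$ in each of degrees one and two, and zero otherwise. The tori $T_{ij}$ with $i,j\in\{1,2\}$ form a basis of $H_2(X)$. The following curves form a basis of $H_1(X)$:
$$a_1\times\mathrm{pt}\subset T_{11},\quad \mathrm{pt}\times a_2\subset T_{12},\quad a_2\times\mathrm{pt}\subset T_{22},\quad \mathrm{pt}\times a_1\subset T_{21}.$$

Let $E$ be the trefoil exterior. For each of these four tori, attach a copy of $E\times I$ to $X$. Do this by identifying $\partial E\times I$ with a bicollar $T_{ij}\times I\subset\partial X$, sending the longitude of the knot to the listed curve. Call the result $A_4$.

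The homology of $(E,\partial E)$ is $\mathbb Z$ in degrees two and three, and zero otherwise. The boundaries of the generators are the longitude and the torus. So the connecting maps $H_{k+1}(A_4,X)\to\widetilde H_k(X)$ are all isomorphisms, and $A_4$ is acyclic.

The union of the four bicollars is good. So is the closure of its complement in $\partial X$, since it can be cut into copies of $S^1\times P$. By Lemma 4.1(b), $X$ is taut with these two faces. The product $E\times I$ is taut with its natural faces. By Lemma 2.2, $A_4$ is taut. ∎

Define $A_{4k+4}$ inductively by applying Lemma 8.1 to $A_{4k}$ and $A_4$. Each $A_{4k}$ is a taut acyclic $4k$-manifold. It is smoothable, since the smoothing obstructions lie in cohomology groups that vanish [HM].

Its double is a closed smooth manifold, aspherical by Lemma 2.2. By Lefschetz duality and the Mayer–Vietoris sequence, the double has the integral homology of $S^{4k}$.

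Finally, this double is the boundary of the acyclic manifold $A_{4k}\times I$. Applying Theorem A to $A_{4k}\times I$ gives a smooth taut acyclic manifold of dimension $4k+1$. Theorem B is proved. ∎
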